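\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{HJ}{Hales--Jewett theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}

\title{Combinatorial lines of length three below the double exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a subset of $[3]^n$ with no combinatorial line has density at most $2\exp(-c(\log\log n)^{1/13})$ for some constant $c>0$. In particular, the Hales--Jewett number $HJ(3,r)$ is at most $2^{2^{O((\log r)^{13})}}$.
\end{abstract}

\section{Introduction}

One of the basic facts of Ramsey theory, due to Hales and Jewett~\cite{HJ63}, is that a cube of large dimension cannot be split into a few pieces without some piece containing a line. To be precise, write $[k]=\{1,\dots,k\}$. An $m$-dimensional subspace of $[k]^n$ is formed by choosing $m$ disjoint non-empty sets of coordinates, fixing the letters in all other coordinates and taking all words that are constant on each of the chosen sets. A combinatorial line is a subspace of dimension one.

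\begin{HJ}
Given positive integers $k$ and $r$, if $n$ is sufficiently large, then some colour class of each $r$-colouring of $[k]^n$ contains a combinatorial line.
\end{HJ}

Let $HJ(k,r)$ be the least such $n$. Shelah~\cite{S88} gave a primitive recursive bound for this function, which for $k=3$ is a tower whose height grows with $r$. Conlon~\cite{C22} showed that $HJ(3,r)\le 2^{2^{cr}}$. Mouhib~\cite{M26} recently refined his argument to give $HJ(3,r)<r^{2^r}$, noting that it remained open whether the growth is less than double exponential. We show that it is.

\begin{theorem}\label{main}
There is a constant $C$ such that, for all $r\ge2$,
\[HJ(3,r)\le 2^{2^{C(\log r)^{13}}}.\]
\end{theorem}

In fact, the line can be found in the largest colour class, so that Theorem~\ref{main} follows from the case $\delta=1/r$ of the next result.

\begin{theorem}\label{density}
There is a constant $C$ such that if $0<\delta\le1$ and $\log\log n\ge C(\log(2/\delta))^{13}$, then every $A\subseteq[3]^n$ with $|A|\ge\delta3^n$ contains a combinatorial line.
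\end{theorem}

That dense sets contain lines was first proved by Furstenberg and Katznelson~\cite{FK91}. For three letters, Polymath~\cite{P12} obtained a bound of tower type, and Bhangale, Khot, Liu and Minzer~\cite{BKLM} showed that density $C(\log\log\log\log n)^{-c}$ suffices. Theorem~\ref{density} lowers this to $2\exp(-c(\log\log n)^{1/13})$.

Our argument owes much to work on corners. Like~\cite{BKLM}, which adapts the strategy of Shkredov~\cite{Sh06}, we measure $A$ relative to an intersection of the insensitive sets of~\cite{P12}, and we pass to subspaces whose dimension is a power of the current one. From the quasipolynomial corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS} we take the use of three such sets, one much denser than the others, together with relative sifting. The main new ingredient is an elementary Bogolyubov-type lemma for the cube, saying that convolutions are almost constant on large subspaces. It replaces the inverse theorems used in~\cite{BKLM} and is proved by applying Shelah's pigeonhole argument along a chain to operators rather than colours. We combine it with a single extremal choice, which does the work of both the density increment and the uniformisation steps in earlier proofs.

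\section{The proof}

We begin with three lemmas on random multisets and one on bipartite graphs. Let $W$ be a finite set, let $\Omega$ be the set of finite multisets of elements of $W$, with union written as addition, and let $\ell>0$. A \emph{Poisson multiset} is a random $P\in\Omega$ whose multiplicities $P(w)$ are independent Poisson variables of mean $\ell/|W|$. Throughout, $P$ and $Q$ are independent Poisson multisets and $Z=P+Q$.

\begin{lemma}\label{shift}
If $C$ is the sum of $h$ independent uniform elements of $W$ and $F:\Omega\to[-1,1]$, then
\[\E_C\big|\E_PF(P+C)-\E_PF(P)\big|\le h/\sqrt\ell.\]
\end{lemma}

\begin{proof}
By telescoping, we may assume that $h=1$. Let $s(w)\in\{\pm1\}$ be the sign of $\E F(P+w)-\E F(P)$ and put $Y=\ell^{-1}\sum_ws(w)P(w)$. Since $\E[P(w)F(P)]=\frac{\ell}{|W|}\E F(P+w)$, the left-hand side equals $\E[F(P)(Y-\E Y)]$. This is at most $\sqrt{\operatorname{Var}Y}=1/\sqrt\ell$.
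\end{proof}

For $f,g:\Omega\to[0,1]$, define $(f*g)(z)=\E[f(P)g(Q)\mid Z=z]$, and let $\cC$ be the convex hull of these functions. The next lemma finds almost periods for members of $\cC$. What matters is that $\ell$ need only be polynomial in $m$.

\begin{lemma}\label{period}
Let $0<\tau\le1/2$, let $m\ge1/\tau$ be an integer and let $\ell\ge m^{100\tau^{-4}}$. For each $\phi\in\cC$, there is a random non-empty multiset $D$ such that if $R$ is a sum of at most $m$ copies of $D$, independent of each other and of $P$ and $Q$, then
\begin{itemize}
\item[(i)] $|\E F(P+R)-\E F(P)|\le m^{-10}$ for all $F:\Omega\to[-1,1]$;
\item[(ii)] $\E(\phi(Z+R)-\phi(Z))^2\le11\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the real $L^2$ space of the law of $P$ and use the Hilbert--Schmidt norm for operators. For $C\in\Omega$, let $M_C$ be the self-adjoint operator given by $M_Cg(P)=\E_Q\phi(P+Q+C)g(Q)$, and let $M=M_\emptyset$. Note that $\|M_C\|\le1$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto the spans of the eigenvectors of $M^2$ with eigenvalue at least $\tau^2$ and at least $\tau^2/2$, respectively. Their ranks are at most $\tau^{-2}$ and $2\tau^{-2}$. Put $H=\lfloor m^{8\tau^{-4}}\rfloor$, so that $H^3/\sqrt\ell\le m^{-26}$.

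Suppose that $C$ is a sum of at most $H$ independent uniform elements. The kernel of $M_C^2-M^2$ at $(P,P')$ is $\E_QF(Q+C)-\E_QF(Q)$, where $F(Q)=\phi(P+Q)\phi(P'+Q)\in[0,1]$. Lemma~\ref{shift} therefore gives $\E_C\|M_C^2-M^2\|^2\le H/\sqrt\ell$. As $M_C$ commutes with $M_C^2$, we have $\|M_CM^2-M^2M_C\|\le2\|M_C^2-M^2\|$. In an eigenbasis for $M^2$, each entry of this commutator is the corresponding entry of $M_C$ times a difference of two eigenvalues. For the entries of $(1-\Pi')M_C\Pi$, that difference is at least $\tau^2/2$. Hence
\begin{equation}\label{leak}
\E_C\|(1-\Pi')M_C\Pi\|^2\le16\tau^{-4}H/\sqrt\ell.
\end{equation}

Now take $H$ independent uniform elements of $W$ and, for $0\le h\le H$, let $C_h$ be the sum of the first $h$. The $H+1$ operators $\Pi'M_{C_h}\Pi$ lie in the unit ball of a Euclidean space of dimension at most $2\tau^{-4}$. By volume, an $m^{-2}$-separated subset of this ball has at most $(3m^2)^{2\tau^{-4}}<H+1$ points. There are therefore fixed indices $h<h'$ such that, with $C=C_h$ and $D_0=C_{h'}-C_h$, the event
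\[\mathcal E=\big\{\|\Pi'(M_{C+D_0}-M_C)\Pi\|\le m^{-2}\big\}\]
has probability at least $H^{-2}$. Let $D$ have the law of $D_0$ conditioned on $\mathcal E$. Conditioning increases the mean of a non-negative variable by a factor of at most $H^2$, so Lemma~\ref{shift} gives $|\E F(P+D)-\E F(P)|\le m^{-26}$ whenever $|F|\le1$. Part (i) follows by telescoping.

For (ii), let $\Phi(P)$ be the vector $\Pi\phi(P+\cdot)$, which has norm at most $1$. Then
\[\|(M_{C+D_0}-M_C)\Pi\|^2=\E_P\|\Phi(P+C+D_0)-\Phi(P+C)\|^2.\]
Before conditioning, $C$ and $D_0$ are independent. By Lemma~\ref{shift}, the right-hand side thus differs from $\E_P\|\Phi(P+D_0)-\Phi(P)\|^2$ by a quantity whose absolute value has mean at most $4H/\sqrt\ell$. On $\mathcal E$, the left-hand side is at most $m^{-4}+2\|(1-\Pi')M_{C+D_0}\Pi\|^2+2\|(1-\Pi')M_C\Pi\|^2$. Using~\eqref{leak}, we get
\[\E\|\Phi(P+D)-\Phi(P)\|^2\le m^{-4}+(64\tau^{-4}+4)H^3/\sqrt\ell\le2m^{-4}.\]
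Adding the summands of $R$ one at a time and applying (i) to those already added, we find that
\[\E\|\Phi(P+R)-\Phi(P)\|\le m(\sqrt2\,m^{-2}+2m^{-10})\le2\tau.\]

For $g:\Omega\to[0,1]$, we have $Mg(P)=\langle\Phi(P),g\rangle+e(P)$, where $e=M(1-\Pi)g$ satisfies $|e|\le1$ and $\|e\|\le\tau$. By (i), $\E|e(P+R)|\le2\tau$, so $\E|Mg(P)-Mg(P+R)|\le5\tau$. It follows that, for all $f,g:\Omega\to[0,1]$,
\[\E\,(f*g)(Z)\big(\phi(Z)-\phi(Z+R)\big)=\E f(P)\big(Mg(P)-Mg(P+R)\big)\le5\tau.\]
By convexity, the same bound holds with $\phi$ in place of $f*g$. Since (i) also gives $\E\phi(Z+R)^2\le\E\phi(Z)^2+\tau$, part (ii) follows on expanding the square.
\end{proof}

To transfer this to the cube, suppose that $m$ is an integer and
\begin{equation}\label{scales}
0<\gamma\le1/100,\qquad m\ge\gamma^{-5},\qquad\ell\ge m^{100\gamma^{-20}},\qquad|W|\ge\ell^3.
\end{equation}
Call a multiset \emph{proper} if it has no repeated element and has size less than $|W|/2$. The probability that $Z$ is not proper is at most $(2\ell^2+4\ell)/|W|\le1/m\le\gamma$. For $\{i,j,k\}=[3]$ with $i<j$, let $x^k=x^k(P,Q)\in[3]^W$ be the word with letter $i$ on the elements of $P$, letter $j$ on the remaining elements of $Q$ and letter $k$ elsewhere. Call $\chi:\Omega\to[0,1]$ \emph{simple} if $\chi=\omega\circ\phi$ for some $\phi\in\cC$ and some $\gamma^{-1}$-Lipschitz function $\omega:[0,1]\to[0,1]$.

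\begin{lemma}\label{tile}
Assume~\eqref{scales}. For each $k\in[3]$ and each simple $\chi$, there is a random pair $(U,\zeta)$, with $U$ an $m$-dimensional subspace of $[3]^W$ and $\zeta\in[0,1]$, such that, for all $F:[3]^W\to[-1,1]$,
\[|\E F(x^k)-\E\mu_U(F)|\le\gamma\qquad\text{and}\qquad|\E F(x^k)\chi(Z)-\E\mu_U(F)\zeta|\le\gamma,\]
where $\mu_U(F)$ denotes the average of $F$ over $U$.
\end{lemma}

\begin{proof}
Write $\chi=\omega\circ\phi$, apply Lemma~\ref{period} with $\tau=\gamma^5$ and take independent copies $D_1,\dots,D_m$ of $D$. For a uniform $\xi\in[3]^m$, put
\[P'=P+\sum_{t:\,\xi_t=i}D_t,\qquad Q'=Q+\sum_{t:\,\xi_t=j}D_t.\]
If $Z+D_1+\dots+D_m$ is proper, then $x^k(P',Q')$ runs over an $m$-dimensional subspace $U$ as $\xi$ varies. Otherwise, which by (i) has probability at most $2/m$, let $U$ be an arbitrary $m$-dimensional subspace. Let $\zeta=\chi(Z)$. In the list
\[\E F(x^k(P,Q))\chi(Z),\quad\E F(x^k(P',Q'))\chi(P'+Q'),\quad\E F(x^k(P',Q'))\chi(Z),\quad\E\mu_U(F)\zeta,\]
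the first two terms differ by at most $2/m$, by two applications of (i) for each $\xi$. The middle two differ by at most $\gamma^{-1}\sqrt{11\tau}\le\gamma/2$, by (ii), and the last two by at most $4/m$. This proves the second estimate. Omitting $\chi$ and $\zeta$ from the list proves the first.
\end{proof}

The last lemma is a variant of the relative sifting theorem of~\cite{JLLOS}, combined with the positivity argument of Kelley and Meka~\cite{KM23} and Kelley, Lovett and Meka~\cite{KLM24}. We include a proof, based on their ideas, of the form we need. For a subset $S$ of a probability space, $|S|$ will denote its measure.

\begin{lemma}\label{sift}
Let $L$ be a positive integer, let $p\ge100L$ be an even integer and let $\Lambda\ge e^{5000pL^2}$. Let $\mathcal X$ and $\mathcal Z$ be countable probability spaces and let $G:\mathcal X\times\mathcal Z\to[0,\Lambda]$ be such that every row $G_x=G(x,\cdot)$ has mean $1$. Suppose that
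\begin{itemize}
\item[(a)] $\E\,G(x,z)f(x)g(z)\le e^{3L}\,\E f\,\E g+\Lambda^{-20p}$ for all $[0,1]$-valued $f$ and $g$;
\item[(b)] $G$ has mean less than $1.1$ on $S\times T$ whenever $|S|\ge e^{-49pL}$ and $|T|\ge e^{-400L^2}$.
\end{itemize}
Then $\E_{x,y\in\mathcal X}\langle G_x-1,G_y-1\rangle^p\le2^{-p}$.
\end{lemma}

\begin{proof}
Suppose not, and put $K=e^{3L}$, $\beta=e^{-49pL}$, $t=100L$ and $c(x,y)=\langle G_x,G_y\rangle$. Every moment $\E(c-1)^q=\|\E_x(G_x-1)^{\otimes q}\|^2$ is non-negative, so
\[\E c^{4p}\ge\binom{4p}{p}2^{-p}\ge2^p\ge1.15^{4p}+1.\]
On the other hand, $\E c^{8p}$ is the homomorphism density in $G$ of the complete bipartite graph with parts of sizes $2$ and $8p$. Once all variables other than the ends of one edge are fixed, the product over the other edges is a function of one end times a function of the other. We may therefore use (a) to delete the $16p$ edges in turn, which gives
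\[\E c^{8p}\le K^{16p}+16p\Lambda^{16p}\Lambda^{-20p}\le1/(2\beta).\]
By Cauchy--Schwarz, $c\ge1.15$ on a set of measure at least $2\beta$. Thus, if $S_y=\{x:c(x,y)\ge1.15\}$, the set $\mathcal Y=\{y:|S_y|\ge\beta\}$ has measure at least $\beta$.

For $y\in\mathcal Y$, let $h_y$ be the mean of $G_x$ over $x\in S_y$. Then $\langle G_y,h_y\rangle\ge1.15$, so $\E_zG(y,z)h_y(z)^t\ge1.15^t$ by Jensen's inequality. Now
\[\frac{1_{\mathcal Y}(y)}{|\mathcal Y|}h_y(z)^t=\E_{x_1,\dots,x_t}\bigg(\frac{1_{\mathcal Y}(y)}{|\mathcal Y|}\prod_{i=1}^t\frac{1_{S_y}(x_i)}{|S_y|}\bigg)\bigg(\prod_{i=1}^tG(x_i,z)\bigg),\]
where the first bracket is a function of $y$ bounded by $\beta^{-t-1}\le\Lambda$ and the second is a function of $z$ bounded by $\Lambda^p$. Multiplying by $G(y,z)$, averaging and applying (a), we get $1.15^t\le K\,\E_{y\in\mathcal Y}\E_zh_y(z)^t+1$. Since $1.15^t\ge3K\cdot1.1^t$, some $y\in\mathcal Y$ has $\E h_y^t\ge1.1^t+1$.

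Applying (a) to $S_y\times\{h_y>2K\}$ shows that $|\{h_y>2K\}|\le\Lambda^{-20p}/\beta$, so this set contributes at most $1/2$ to $\E h_y^t$. Hence $T=\{h_y\ge1.1\}$ has measure at least $\frac12(2K)^{-t}\ge e^{-400L^2}$. But then $S_y\times T$ violates (b).
\end{proof}

We are now ready to prove Theorem~\ref{density}. Let $\eps$ be a small absolute constant with $1/\eps$ an integer. Constants in $O(\cdot)$ notation will be absolute and independent of $\eps$. Let $L$ be the least integer which is at least $\log(1/\delta)$ and at least a large constant depending on $\eps$. Set
\[b=\frac{\eps}{L^2},\quad p=\frac{2L}{b},\quad a=\frac{\eps}{pL},\quad\Lambda=e^{2L/a},\quad\gamma=\Lambda^{-30p},\quad\sigma=\eps^5a,\quad\theta=\gamma^{21},\]
and define $\kappa$ by $\theta^{-\kappa}=1+\sigma$. Then $\log(1/\gamma)$ is of order $L^8$ and $1/\kappa$ is of order $L^{12}$, with constants depending on $\eps$. For $C$ large, the hypothesis of the theorem therefore gives
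\begin{equation}\label{nlarge}
\log n\ge\gamma^{-22}e^{L/\kappa}.
\end{equation}

A \emph{triple} on a subspace $V$ of $[3]^n$ consists of functions $X_1,X_2,X_3:V\to[0,1]$ such that $X_i(x)$ depends only on the set of coordinates where $x$ has letter $i$. For $I\subseteq[3]$, write $X_I=\prod_{i\in I}X_i$, with the same convention for other quantities indexed by $[3]$, and let $X_*=1_AX_{123}$. Define weights with sum $1$ by taking $w_{123}=1-b-6a$, $w_{12}=b$ and $w_I=a$ for the other six sets $I$, including $\emptyset$. Choose $V$ and $X$ to maximise
\[\Psi(V,X)=\left(\frac{\log\dim V}{\log n}\right)^\kappa\prod_{I\subseteq[3]}\left(\frac{\mu_V(X_*)}{\mu_V(X_I)}\right)^{w_I},\]
where $\Psi=0$ if $\mu_V(X_*)=0$. Each of the nine factors is at most $1$. In particular, $\Psi\le\mu_V(X_*)^a$, so $\Psi$ is continuous in $X$ and the maximum exists. Identify $V$ with $[3]^N$ and write $\mu=\mu_V$ and $\alpha=\mu(X_*)$. The constant triple $1$ on $[3]^n$ shows that the maximum, and hence each factor, is at least $e^{-L}$. With~\eqref{nlarge}, this gives
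\begin{equation}\label{sizes}
\log N\ge\gamma^{-22},\qquad\alpha\ge\Lambda^{-1/2},\qquad\mu(X_{12})\le e^{p/2}\alpha,\qquad\mu(X_{123})\le e^{2L}\alpha.
\end{equation}
As $\mu(X_I)\ge\alpha$ for all $I$, additive errors of size $\gamma$ will be negligible below.

Let $m=\lceil N^\theta\rceil$, $\ell=m^{100\gamma^{-20}}$ and $N_0=\lceil\ell^3\rceil$. Then~\eqref{scales} holds whenever $|W|=N_0$, and $N_0\le\lceil N^{600\gamma}\rceil\le N^{1/4}$. By maximality, every triple $Y$ on an $m$-dimensional subspace $U\subseteq V$ satisfies
\begin{equation}\label{max}
\frac{\mu_U(Y_*)}{\alpha}\le(1+\sigma)\prod_I\left(\frac{\mu_U(Y_I)}{\mu(X_I)}\right)^{w_I}.
\end{equation}
We first use this with $Y=X$.

\begin{claim}\label{regular}
One can choose $W\subseteq[N]$ of size $N_0$ and fix the coordinates outside $W$, thereby identifying $[3]^W$ with a subspace of $V$, so that
\[|\E F(x^k)\chi(Z)-\mu(F)\,\E\chi(Z)|\le\eps^2\mu(F)\]
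for all $k\in[3]$, all simple $\chi$ and all $F\in\{X_*\}\cup\{X_I:I\subseteq[3]\}$.
\end{claim}

\begin{proof}
Let $\Delta=(1+\sigma)\sum_Iw_IX_I/\mu(X_I)-X_*/\alpha$, so that $|\Delta|\le\Lambda$ and $\mu(\Delta)=\sigma$. For an $m$-dimensional subspace $U\subseteq V$, put $r(F)=\mu_U(F)/\mu(F)$. By~\eqref{max}, for every $J\subseteq[3]$,
\begin{equation}\label{defect}
\mu_U(\Delta)\ge(1+\sigma)\Big(\sum_Iw_Ir(X_I)-\prod_Ir(X_I)^{w_I}\Big)\ge a\big(\sqrt{r(X_J)}-1\big)^2.
\end{equation}
The second step is the weighted AM--GM inequality, applied, if $J\neq\emptyset$, after moving weight $a$ from each of $r(X_J)$ and $r(X_\emptyset)=1$ to $\sqrt{r(X_J)}$.

Choose $W$ and the letters outside it uniformly at random. The density of the resulting law of $x^k$ with respect to $\mu$ is an average of functions equal to $3^{N_0}$ on the words with a given pattern on $W$ and to $0$ elsewhere. With $W'$ an independent copy of $W$, its second moment is therefore at most
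\[\E3^{|W\cap W'|}\le\sum_t\binom{N_0}{t}2^t(N_0/N)^t\le e^{2N_0^2/N}\le1+\gamma^2.\]
So this density is within $\gamma$ of $1$ in $L^1$, and we may fix $W$ and the outside letters so that $\sum_k\E\Delta(x^k)\le3\sigma+3\Lambda\gamma$. By Lemma~\ref{tile} and~\eqref{defect}, each summand is at least $-\Lambda\gamma$, so each is at most $3\sigma+5\Lambda\gamma$.

Given $k$ and $\chi$, take $(U,\zeta)$ from Lemma~\ref{tile}. Then $\E\mu_U(\Delta)\le3\sigma+6\Lambda\gamma\le4\sigma$. By~\eqref{defect}, $\E(\sqrt{r(X_J)}-1)^2\le4\eps^5$, whence $\E|r(X_J)-1|=O(\eps^{5/2})$ for all $J$. Since $r(X_*)=(1+\sigma)\sum_Iw_Ir(X_I)-\mu_U(\Delta)$ and $\mu_U(\Delta)\ge0$, we also have $\E|r(X_*)-1|=O(\eps^{5/2})$. The claim follows by applying the second estimate of Lemma~\ref{tile} to $F-\mu(F)$.
\end{proof}

From now on, we work in $[3]^W$. Let $P_1,P_2,P_3$ be independent Poisson multisets and, for $\{i,j,k\}=[3]$ with $i<j$, write $Z_k=P_i+P_j$ and $x^k=x^k(P_i,P_j)$. Let $u_i(P)$ be the value of $X_i$ on the words having letter $i$ exactly on the elements of $P$. For proper $z$, let $v_k(z)$ be the value of $X_k$ on the words having letter $k$ exactly on $W\setminus z$, and let $v_k(z)=0$ otherwise. If $Z_k$ is proper, as it is with probability at least $1-\gamma$, then
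\[X_i(x^k)=u_i(P_i),\qquad X_j(x^k)=u_j(P_j),\qquad X_k(x^k)=v_k(Z_k).\]
Put $d_i=\E u_i(P_i)$. In the next two claims, functions such as $v_k$, $\phi$ and $\chi$ are evaluated at $Z_k$ inside expectations.

\begin{claim}\label{product}
We have $\mu(X_I)=(1+O(\eps^2))d_I$ if $|I|\le2$, and $\mu(X_{123})\ge(1-O(\eps))d_{123}$.
\end{claim}

\begin{proof}
If $k\notin I$, then $|\E X_I(x^k)-d_I|\le\gamma$ by independence, so the first statement follows from Claim~\ref{regular} with $\chi=1$. For the second, take $k=3$, $\phi=u_1*u_2$ and $\chi=\min(1,\phi/d_{12})$. Both $\chi$ and $1-\chi$ are simple. Claim~\ref{regular}, applied to $X_{12}$ and $1-\chi$, gives
\[d_{12}\,\E\chi(1-\chi)=\E\phi(1-\chi)\ge d_{12}\big(\E(1-\chi)-O(\eps^2)\big).\]
Thus $\E(1-\chi)^2=O(\eps^2)$ and $\E\chi\ge1-O(\eps)$. Applying Claim~\ref{regular} to $X_{123}$ and to $X_3$, we conclude that
\[(1+\eps^2)\mu(X_{123})\ge\E X_{123}(x^3)\ge\E v_3\phi\ge d_{12}\,\E v_3\chi\ge(1-O(\eps))d_{123}.\qedhere\]
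\end{proof}

We next trim $v_k$ so that the bipartite graph $v_k(P_i+P_j)$ has no dense spots. The use of duality here is borrowed from proofs of the dense model theorem~\cite{G10,RTTV}. We need the following form of the minimax theorem~\cite{F53}: if $B(\rho,\phi)$ is affine in each variable and continuous in $\rho$, where $\rho$ ranges over a compact convex subset of a Hausdorff topological vector space and $\phi$ over a convex set, then $\min_\rho\sup_\phi B=\sup_\phi\min_\rho B$.

\begin{claim}\label{prune}
For each $k$, there is $\rho_k:\Omega\to[0,1]$ such that $\E X_*(x^k)\rho_k=O(\eps)\alpha$ and such that $v_k'=(1-\rho_k)v_k$ satisfies, for all $f,g:\Omega\to[0,1]$,
\[\E v_k'(P_i+P_j)f(P_i)g(P_j)\le(1+\eps)d_k\,\E f(P_i)\,\E g(P_j)+\gamma.\]
\end{claim}

\begin{proof}
For $\rho\in[0,1]^\Omega$, with the product topology, and $\phi\in\cC$, let
\[B(\rho,\phi)=\frac1\alpha\E X_*(x^k)\rho+\frac1{\gamma d_k}\E v_k(1-\rho)\phi-\frac{1+\eps}\gamma\E\phi.\]
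This is continuous in $\rho$ by dominated convergence. Given $\phi$, take $\rho=\min(1,\eps\phi/\gamma)$. Then $\rho$ and $\rho(1-\rho)$ are simple and $(1-\rho)\phi/\gamma=\rho(1-\rho)/\eps$. By Claims~\ref{regular} and~\ref{product},
\[B(\rho,\phi)\le\E\rho+\eps^2+\frac{\E\rho(1-\rho)+O(\eps^2)}\eps-\frac{1+\eps}\gamma\E\phi\le O(\eps),\]
since $\rho\le\eps\phi/\gamma$. By the minimax theorem, a single $\rho_k$ satisfies $B(\rho_k,\phi)\le O(\eps)\le1$ for all $\phi\in\cC$. Taking $\phi=0$ gives the first assertion, and taking $\phi=f*g$ gives the second.
\end{proof}

Let $\Omega_i$ be the set $\Omega$ with the probability measure obtained by weighting the law of $P_i$ by $u_i/d_i$. Integrals and measures of sets will refer to these spaces. Define $G_k:\Omega_i\times\Omega_j\to[0,1/\alpha]$ by
\[G_k(P_i,P_j)=\frac{d_id_j}\alpha\,1_A(x^k)\,v'_k(P_i+P_j).\]
For $f,g:\Omega\to[0,1]$, we then have
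\begin{equation}\label{unfold}
\int G_k(P_i,P_j)f(P_i)g(P_j)=\frac1\alpha\E\,1_A(x^k)\,(u_if)(P_i)\,(u_jg)(P_j)\,v_k'(Z_k).
\end{equation}
Hence Claims~\ref{regular}--\ref{prune} and the last bound in~\eqref{sizes} give
\begin{equation}\label{crude}
\int G_k\ge1-O(\eps)\qquad\text{and}\qquad\int G_k(P_i,P_j)f(P_i)g(P_j)\le2e^{2L}\int_{\Omega_i}f\int_{\Omega_j}g+\frac\gamma\alpha.
\end{equation}
A second use of maximality removes the factor $2e^{2L}$ for rectangles that are not too small. Let $\eta_1=\eta_2=e^{-50pL}$ and $\eta_3=e^{-400L^2}$.

\begin{claim}\label{spread}
For all $S\subseteq\Omega_i$ and $T\subseteq\Omega_j$,
\[\int_{S\times T}G_k\le(1+O(\eps))\max(|S|,\eta_i)\max(|T|,\eta_j).\]
\end{claim}

\begin{proof}
Let $s_i$ and $s_j$ be the two maxima and let $s_k=1$. For $x\in[3]^W$, write $x^{-1}(i)$ for the set of coordinates in $W$ with letter $i$, and define a triple by
\[Y_i(x)=(u_i1_S)(x^{-1}(i)),\qquad Y_j(x)=(u_j1_T)(x^{-1}(j)),\qquad Y_k(x)=v_k'(W\setminus x^{-1}(k)).\]
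For every $I$, we have $\E Y_I(x^k)\le(1+\eps)d_Is_I+2\gamma$. This follows from independence if $k\notin I$, and from Claim~\ref{prune}, with $f\in\{1,u_i1_S\}$ and $g\in\{1,u_j1_T\}$, if $k\in I$. Take $U$ from Lemma~\ref{tile} with $\chi=1$. As $\mu(X_I)s_I\ge1/\Lambda$, Claim~\ref{product} gives $\E\mu_U(Y_I)\le(1+O(\eps))\mu(X_I)s_I$. By~\eqref{unfold}, \eqref{max} and H\"older's inequality,
\[\int_{S\times T}G_k\le\frac{\E Y_*(x^k)}\alpha\le\frac{\E\mu_U(Y_*)+\gamma}\alpha\le(1+O(\eps))\prod_Is_I^{w_I}=(1+O(\eps))(s_1s_2)^{1-4a}s_3^{1-3a-b}.\]
It remains to note that $(s_1s_2)^{-4a}\le e^{400\eps}$ and $s_3^{-3a-b}\le e^{1600\eps}$.
\end{proof}

To finish, we find a triangle in the tripartite graph formed by $G_1$, $G_2$ and $G_3$. Let $\Omega_1'$ be the set of $P_1\in\Omega_1$ with $\int G_2(P_1,\cdot)\ge0.99$. By~\eqref{crude} and Claim~\ref{spread},
\[1-O(\eps)\le\int G_2\le0.99(1-|\Omega_1'|)+(1+O(\eps))(|\Omega_1'|+\eta_1),\]
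so $|\Omega_1'|\ge1-O(\eps)$. The same holds for the set $\Omega_2'$ of $P_2\in\Omega_2$ with $\int G_1(P_2,\cdot)\ge0.99$. By Claim~\ref{spread}, the integral of $G_3$ outside $\Omega_1'\times\Omega_2'$ is $O(\eps)$, so its integral inside is at least $1/2$. Moreover, $G_3\le d_{12}/\alpha\le2e^{p/2}$ by~\eqref{sizes} and Claim~\ref{product}. Therefore $G_3$ is positive on a proportion at least $e^{-p/2}/4>2^{-p}$ of $\Omega_1'\times\Omega_2'$.

Give $\Omega_1'$ and $\Omega_2'$ their conditional measures. Let $G$ and $G'$ be the restrictions of $G_2$ to $\Omega_1'\times\Omega_3$ and of $G_1$ to $\Omega_2'\times\Omega_3$, with each row rescaled to have mean $1$. The rescaling increases values by a factor of at most $1/0.99$. Both functions thus satisfy the hypotheses of Lemma~\ref{sift}, with (a) coming from~\eqref{crude} and (b) from Claim~\ref{spread}. By Cauchy--Schwarz,
\[\E_{x\in\Omega_1',\,y\in\Omega_2'}\langle G_x-1,G_y'-1\rangle^p=\big\langle\E_x(G_x-1)^{\otimes p},\E_y(G_y'-1)^{\otimes p}\big\rangle\le2^{-p}.\]
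If $\langle G_x,G'_y\rangle=0$, then $\langle G_x-1,G_y'-1\rangle=-1$. Since $p$ is even, this happens on a proportion at most $2^{-p}$ of $\Omega_1'\times\Omega_2'$.

There are therefore $P_1,P_2,P_3$ for which $G_3(P_1,P_2)$, $G_2(P_1,P_3)$ and $G_1(P_2,P_3)$ are all positive. The words $x^1,x^2,x^3$ then lie in $A$ and the three sums $P_i+P_j$ are proper. So $P_1,P_2,P_3$ are disjoint sets of total size less than $3|W|/4$, and $x^k$ has letter $i$ on $P_i$ for each $i\in[3]$ and letter $k$ on the non-empty set $W\setminus(P_1\cup P_2\cup P_3)$. These three words form a combinatorial line in $A$, which proves Theorem~\ref{density}.

\vspace{2mm}

We end by noting that a large gap remains. Colouring each word according to the number of ones minus the number of threes, using Behrend's construction~\cite{B46}, gives $HJ(3,r)\ge e^{c(\log r)^2}$, whereas Theorem~\ref{main} is still somewhat weaker than a single exponential in $r$. The second exponential in our bound comes from the drop in dimension from $N$ to $N^\theta$, and avoiding it would seem to require an analogue of Bohr sets in the cube.

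\begin{thebibliography}{99}

\bibitem{B46} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{32} (1946), 331--332.

\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, Reasonable bounds for combinatorial lines of length three, arXiv:2411.15137.

\bibitem{C22} D. Conlon, Monochromatic combinatorial lines of length three, \emph{Proc. Amer. Math. Soc.} \textbf{150} (2022), 1--4.

\bibitem{F53} K. Fan, Minimax theorems, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{39} (1953), 42--47.

\bibitem{FK91} H. Furstenberg and Y. Katznelson, A density version of the Hales--Jewett theorem, \emph{J. Anal. Math.} \textbf{57} (1991), 64--119.

\bibitem{G10} W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, \emph{Bull. Lond. Math. Soc.} \textbf{42} (2010), 573--606.

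\bibitem{HJ63} A. W. Hales and R. I. Jewett, Regularity and positional games, \emph{Trans. Amer. Math. Soc.} \textbf{106} (1963), 222--229.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, Quasipolynomial bounds for the corners theorem, arXiv:2504.07006.

\bibitem{KLM24} Z. Kelley, S. Lovett and R. Meka, Explicit separations between randomized and deterministic number-on-forehead communication, in \emph{Proceedings of STOC 2024}.

\bibitem{KM23} Z. Kelley and R. Meka, Strong bounds for 3-progressions, in \emph{Proceedings of FOCS 2023}, 933--973.

\bibitem{M26} Y. Mouhib, Upper bounds and bracket ceilings for Hales--Jewett numbers, arXiv:2612.00469.

\bibitem{P12} D. H. J. Polymath, A new proof of the density Hales--Jewett theorem, \emph{Ann. of Math.} \textbf{175} (2012), 1283--1327.

\bibitem{RTTV} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, Dense subsets of pseudorandom sets, in \emph{Proceedings of FOCS 2008}, 76--85.

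\bibitem{S88} S. Shelah, Primitive recursive bounds for van der Waerden numbers, \emph{J. Amer. Math. Soc.} \textbf{1} (1988), 683--697.

\bibitem{Sh06} I. D. Shkredov, On a generalization of Szemer\'edi's theorem, \emph{Proc. London Math. Soc.} \textbf{93} (2006), 723--760.

\end{thebibliography}

\end{document}
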